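\documentclass{amsart}

\usepackage{amsmath}
\usepackage{amssymb}

\newcommand{\bE}{{\mathbb E}}
\newcommand{\bK}{{\mathbb K}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\bR}{{\mathbb R}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\Mbar}{\overline{\cM}}
\newcommand{\vac}{|0\rangle}
\newcommand{\lvac}{\langle 0|}
\newcommand{\ep}{\epsilon}
\newcommand{\pd}{\partial}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\DR}{\mathrm{DR}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Aut}{Aut}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
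\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\begin{document}

\title[Quintuple Hodge Integrals and Integrable Hierarchies]
{Quintuple Hodge Integrals and Quantum Integrable Hierarchies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Zhou wrote the generating series of one- and two-partition Calabi--Yau triple Hodge integrals
as vacuum expectation values, and so as $\tau$-functions of the KP and $2$-Toda hierarchies.
We extend his formulas to Calabi--Yau quintuple Hodge integrals,
and hence to triple Hodge integrals with arbitrary weights.
The KP flows are replaced by those of the quantum lattice ILW hierarchy,
which we identify with a quantum double ramification hierarchy.
The same operators compute the integrals with arbitrary descendants.
\end{abstract}
\maketitle

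\section{Introduction}

Let $\Lambda_g^\vee(t)=t^g-\lambda_1t^{g-1}+\dots+(-1)^g\lambda_g$,
where the $\lambda_i$ are the Chern classes of the Hodge bundle $\bE$ on $\Mbar_{g,l}$.
Localization on a toric $d$-fold leads to the Hodge integrals
$$\int_{\Mbar_{g,l}}\frac{\Lambda_g^\vee(t_1)\cdots\Lambda_g^\vee(t_d)}
{(1-w_1\psi_1)\cdots(1-w_l\psi_l)}.$$
They are called Calabi--Yau if $t_1+\dots+t_d=0$.
They are called $k$-partition integrals if the $w_i$ are the parts of $k$ partitions,
divided respectively by $k$ of the weights $t_j$.
For $d=3$, Zhou \cite{Zho} used the formulas of \cite{LLZ1,LLZ2} to write the generating series of
the two-partition Calabi--Yau integrals as
\begin{equation}\label{eqn:Zhou}
\lvac e^{\sum p_n^-\alpha_n/n}\,q^{(r+1)K}\,\Gamma_-\Gamma_+\,q^{(1/r+1)K}\,e^{\sum p_n^+\alpha_{-n}/n}\vac .
\end{equation}
Here $K$ is the cut-and-join operator and $\Gamma_\pm$ are explicit exponentials of the bosons $\alpha_{\pm n}$.
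He concluded that the series is a $\tau$-function of the $2$-Toda hierarchy,
and of the KP hierarchy when there is one partition.

Zhou's theorem has been extended to three partitions by Wang, Yang and Zhou \cite{WYZ},
as predicted in \cite{ADKMV}.
It has been extended to arbitrary descendants by Alexandrov \cite{Ale} and Kramer \cite{Kra},
following Kazarian \cite{Kaz}, and the same integrals obey the fractional Volterra hierarchy \cite{LYZZ}.
These results all concern Calabi--Yau triple integrals or their limits.
By \cite{Ale}, this is the only family whose Givental operators are
Heisenberg--Virasoro symmetries of the KP hierarchy.
For $d=5$ the Calabi--Yau integrals underlie refined Gromov--Witten theory \cite{BS}.
Giacchetto, Pandharipande and Schuler \cite{GPS} conjectured formulas for them
when each partition has at most one box, and verified these in two special regimes.

We extend (\ref{eqn:Zhou}) to $d=5$, for all partitions and all genera.
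Write the five weights as $\ep_1,\ep_2,\ep_3,a_+,a_-$, put $\ep_4=a_++a_-$,
and let $[t]=e^{ut/2}-e^{-ut/2}$, where $u$ records the genus.
Our main result (Theorem \ref{thm:Two}) is that the two-partition series equals
\begin{equation}\label{eqn:Main}
\lvac e^{\sum p_n^-J_n^-/n}\;\Gamma_-\Gamma_+\;e^{\sum p_n^+J_n^+/n}\vac,
\end{equation}
where
\begin{equation}\label{eqn:Gamma}
\Gamma_\pm=\exp\sum_{m\ge1}\frac{(-1)^{m-1}}{m}
\left(\frac{[m\ep_4]}{[m\ep_1][m\ep_2][m\ep_3]}\right)^{1/2}\alpha_{\pm m}.
\end{equation}
The two commuting families $J^+_n$ and $J_n^-$ are twisted Hamiltonians of the
quantum lattice intermediate long wave (ILW) hierarchy,
which is the commutant of the zero mode of one explicit vertex operator.
At $\ep_1+\ep_2=0$, formula (\ref{eqn:Main}) becomes (\ref{eqn:Zhou}).
Sending two weights to infinity removes the Calabi--Yau condition for $d=3$ (Corollary \ref{cor:Triple}).
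We also treat arbitrary $w_i$ (Theorem \ref{thm:All}), and hence three, four or five partitions.

The hierarchy is not new.
It comes from the integrals of motion of \cite{FKSW,FJMM},
whose classical counterpart is studied in \cite{ST}.
Our vertex operators are, up to normalization, the D2 and D6 operators of Kimura and Noshita \cite{KN1,KN2},
who relate their correlators to stable pairs.
A related exponential formula for sheaves appears in \cite{KOO}.
What we prove is that these operators compute Hodge integrals.
A rigidity argument shows that the hierarchy is conjugate to the quantum double ramification hierarchy
\cite{BR} of some unknown Hodge class.
Localization then gives the one-partition formula for that class,
and the symmetry among the five weights determines the class.

Some questions remain open here.
For general weights the $J_n^\pm$ are not fermion bilinears,
and we do not claim Hirota equations for (\ref{eqn:Main}).
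The Hamiltonians are determined recursively by commutation, and we give closed forms for only four of them.
For other Hodge classes we have no explicit replacement for $\Gamma_\pm$.

Section \ref{sec:Pre} collects facts on local operators and double ramification cycles.
Section \ref{sec:ILW} constructs the Hamiltonians.
Sections \ref{sec:One} and \ref{sec:Two} treat one and two partitions,
and Section \ref{sec:All} treats arbitrary descendants.

\section{Preliminaries on Quantum Integrable Hierarchies}
\label{sec:Pre}

\subsection{Local operators}

Let $F=\oplus F^{(n)}$ be the Fock space of the charged free fermions $\psi^\pm$,
with bosons $[\alpha_m,\alpha_n]=m\delta_{m,-n}$. Put
$$Y=e^y,\qquad \pd=d/dy,\qquad \alpha(y)=\sum_m\alpha_mY^{-m},\qquad \cS(t)=\frac{\sinh(t/2)}{t/2}.$$
An element $f$ of $\cA=\bQ[\alpha,\alpha',\alpha'',\dots]$ is called a {\em density}
and is identified with its normally ordered field.
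We write $\bar f=\oint f$ for the coefficient of $Y^0$.
Products $f(y_1)g(y_2)$ are computed by Wick's theorem with the contraction $\Pi(y_1-y_2)$, where
$$\Pi(y)=\frac1{4\sinh^2(y/2)}.$$
In particular $[\bar f,g]$ is the density $f_{(0)}g=\Res_{y_1=y_2}f(y_1)g(y_2)$.
The operators $\bar f$ form a Lie algebra $\cL=\cA/\pd\cA$,
on which $\pd_\alpha=\pd/\pd\alpha$ is a derivation.
Give $\alpha^{(j)}$ the {\em weight} $j+1$.
The bracket of elements of weights at most $r$ and $s$ has weight at most $r+s-1$.

\subsection{Deformations of the free fermion Hamiltonians}

Define $E_r\in\cL$ by
$$\sum_{r\ge0}t^rE_r=\frac1{\cS(t)}\oint\exp\big(t\,\cS(t\pd)\alpha\big),$$
and let $\cE$ be their span.
Then $\pd_\alpha E_r=E_{r-1}$, the elements $E_0,E_1,E_2$ are central, and $E_3=K$.
The next lemma reflects the familiar principle that integrable deformations
are measured by a two-body phase (cf. \cite{SZ}).

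\begin{lemma}\label{lm:Rigid}
{\rm (i)} The centralizer of $E_3$ in $\cL$ is $\cE$.

{\rm (ii)} Suppose $f\in\cL$ satisfies $[E_4,f]\in[E_3,\cL]$ and $\pd_\alpha f\in\cE$. Then
$$f\equiv[E_3,\bar b]+\sum_{j\ge1}c_j\oint(\alpha^{(j)})^2 \pmod{\cE},$$
where $b\in\bQ[\alpha',\alpha'',\dots]$ has no constant or linear terms, and $\bar b$ and the $c_j$ are unique.
If $f$ has weight at most $r$, then $b$ can be taken of weight at most $r-2$, and $c_j=0$ for $2j+2>r$.
\end{lemma}

\begin{proof}
Pass to the normal ordering whose contraction is $y^{-2}$.
This changes densities by terms of lower weight, and it commutes with $\pd$ and $\pd_\alpha$.
Now $\cA$ is the Heisenberg vertex algebra, graded by weight.
By the boson-fermion correspondence it is the charge zero part of the exterior algebra on the $\pd^i\psi^\pm$.
Encode $\pd^i\psi^+$ by $k^i$ and $\pd^j\psi^-$ by $(-l)^j$, and put $\pi_r=\sum k_i^r-\sum l_i^r$.
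Then $\cL=\oplus_{m\ge0}\cL_m$, where $\cL_m$ consists of the polynomials antisymmetric in
$k_1,\dots,k_m$ and in $l_1,\dots,l_m$, modulo $\pi_1$.
The element $E_{r+1}$ is $k^r/r!\in\cL_1$.
So $\cE=\cL_0\oplus\cL_1$, and $[E_{r+1},\cdot\,]$ is multiplication by $\pi_r/r!$.

The antisymmetric polynomials form a free module of rank one over the symmetric ones,
and $\pi_1,\dots,\pi_m$ belong to a set of free generators of the latter.
This proves (i).
It also shows that the components of $f$ with $m\ge3$ are divisible by $\pi_2$.
Thus $f\equiv f_2\in\cL_2$ modulo $\cE+[E_3,\cL]$, a subspace stable under $\pd_\alpha$.

Setting $l=k$ identifies $\cL_2/\pi_2\cL_2$ with $(k_1-k_2)^2\bQ[k_1,k_2]^{S_2}$.
On $\cL_m$ the operator $\pd_\alpha=\alpha_{(1)}$ is $\sum(\pd/\pd k_i+\pd/\pd l_i)$ plus a map to $\cL_{m-1}$.
Hence $f_2|_{l=k}$ is translation invariant, so it is a combination of the $(k_1-k_2)^{2j}$ with $j\ge1$.
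Modulo $\cE$, the element $\oint(\alpha^{(j)})^2$ is the antisymmetrization of $(k_1-l_1)^j(k_2-l_2)^j$,
which restricts to a nonzero multiple of $(k_1-k_2)^{2j}$.
This gives the decomposition, with unique $c_j$ and with $\bar b$ unique modulo $\cE$.

Applying $\pd_\alpha$ gives $[E_3,\pd_\alpha\bar b]\in\cE$, so $\pd_\alpha\bar b\in\cE$.
Since $\pd_\alpha$ is surjective on $\cE$ and on $\cA$,
we can arrange first that $\pd_\alpha\bar b=0$ and then that $\pd_\alpha b=0$.
This fixes $\bar b$ up to a constant, and the linear terms of $b$ are derivatives.
Every step respects the grading, which gives the bounds.
\end{proof}

\subsection{Twisted modes}

Put $v=\hbar\alpha$, and extend scalars as needed.
A density {\em of exponent $w$} is an expression $f=e^{wv}P$,
where $P$ is a power series in $\hbar$ whose coefficients are polynomials in $v',v'',\dots$.
Exponents add under $f_{(0)}g$.
If $w\ne0$ and $\bar f=0$, then $f$ is the derivative of a density of exponent $w$.
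Indeed, $wf=\pd f/\pd v$ differs from the variational derivative of $f$ by such a derivative.

We write $f[\varphi]$ for the result of substituting $\varphi$ for $v$.
When $wa\in\bZ$, define
$$f^a=\oint f[v-ay].$$
This is an operator on $F^{(0)}$ which raises the energy by $wa$.
Adding a function to $v$ does not affect Wick's theorem, so
\begin{equation}\label{eqn:Twist}
(\pd f)^a=0,\qquad [f^a,g^a]=(f_{(0)}g)^a .
\end{equation}

\subsection{The quantum double ramification hierarchy}

By a {\em Hodge class} we mean $c=\exp\sum_{k\ge1}s_k\ch_{2k-1}(\bE)$.
By Mumford's relation, $\Lambda(t)=t^{-g}\Lambda_g^\vee(t)$ is a Hodge class, with inverse $\Lambda(-t)$.
The class $\ch_{2k-1}$ vanishes in genus $g<k$.
In genus $k$ it is a nonzero multiple of $\lambda_k\lambda_{k-1}$, so its square vanishes.
By \cite{CMW},
\begin{equation}\label{eqn:kappa}
\int_{\DR_k(m,-m)}\ch_{2k-1}=\kappa_km^{2k},\qquad\kappa_k\neq0 .
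\end{equation}
Here $\DR_g(m_1,\dots,m_n)$ is the double ramification cycle, of dimension $2g-3+n$.
It is a polynomial of degree at most $2g$ in the $m_i$ (\cite{Pix,Spe}, see \cite[\S1.3]{BMP}).
Define
\begin{align*}
Q_c(w)&=1+wv+\sum_{2g-1+n>0}\frac{\hbar^{2g+n}}{n!}\sum_{m_0+\dots+m_n=0}
\int_{\DR_g(m_0,\dots,m_n)}\frac{w^2\,c}{1-w\psi_0}\prod_{i=1}^n\alpha_{m_i}Y^{-m_i},\\
M&=\sum_{2g-2+n>0}(2g-2+n)\frac{\hbar^{2g-2+n}}{n!}\sum_{m_1+\dots+m_n=0}
\int_{\DR_g(m_1,\dots,m_n)}c\;\prod_{i=1}^n\alpha_{m_i}.
\end{align*}
Products are normally ordered, and the terms of $M$ with $n=0$ are omitted.
Buryak and Rossi \cite{BR} proved that the operators $\bar Q_c(w)$ commute, that $\pd Q_c/\pd v=wQ_c$, and that
\begin{equation}\label{eqn:Rec}
\pd\,(\hbar\pd_\hbar-1)Q_c(w)=w\,[M,Q_c(w)].
\end{equation}
Here $\pd_\hbar$ is taken with $\alpha$ and the $s_k$ fixed.
(Their $\epsilon$, $\sqrt{-1}\hbar$ and $p_m$ are our $0$, $\hbar^2$ and $\hbar\alpha_m$.)
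So $Q_c(w)=e^{wv}(1+O(\hbar^2))$ is a density of exponent $w$,
and the coefficients of $e^{-wv}Q_c(w)$ are polynomial in $w$.

\begin{lemma}\label{lm:NoV1}
$Q_c(w)$ does not involve $v'$. Hence $Q_c(n/a)^a=\oint Y^{-n}Q_c(n/a)$.
\end{lemma}

\begin{proof}
Eliminate $m_0$. We must show that $\int_{\DR}\psi_0^dc$ has no term linear in $m_n$.
This is clear for $g=0$.
For $g>0$ let $\pi$ forget the last point.
Then $\psi_0^d=\pi^*\psi_0^d+\delta\,\pi^*\psi_0^{d-1}$,
where $\delta$ is the divisor on which the points $0$ and $n$ collide, and the second term is absent if $d=0$.
The second term gives an integral over $\DR_g(m_0+m_n,m_1,\dots,m_{n-1})$, which is independent of $m_n$.
The first gives a multiple of $m_n^2$, because $\pi_*\DR_g$ is divisible by $m_n^2$
by a theorem of Bae, Molcho and Pixton \cite[\S1.6]{BMP}.
\end{proof}

Write $\bar Q_c(w)=\sum_r(\hbar w)^rh_r$, so that $\pd_\alpha h_r=h_{r-1}$.
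By a dimension count, the degree $d$ part of $c$ contributes to $h_r$
the product of $\hbar^d$ and an element of weight at most $r+d$.
For $c=1$ one has $h_r=E_r$ \cite{BSSZ,BR}.
For every $c$ one has $h_r=E_r$ when $r\le2$,
and $h_3=M/\hbar$ modulo $E_0,E_1$ by the dilaton equation.
In $M$ the class $\ch_{2k-1}$ requires $2g+n=2k+2$ and $g\ge k$.
So the term of $h_3$ linear in $s_k$ is, up to an additive constant,
\begin{equation}\label{eqn:Linear}
(-1)^kk\,\kappa_k\,\hbar^{2k-1}s_k\oint(\alpha^{(k)})^2 .
\end{equation}

\section{The Quantum Lattice ILW Hierarchy}
\label{sec:ILW}

\subsection{Four commuting operators}

Let
$$R=\bQ[\ep_1^{\pm1},\dots,\ep_4^{\pm1}]/(\ep_1+\dots+\ep_4),$$
with fraction field $\bK$.
Put $e_4=\ep_1\ep_2\ep_3\ep_4$ and $\hbar^2=u^2e_4$.
For $1\le i\le4$ define
$$D_i=\frac{\prod_{j=1}^4\cS(u\ep_j\pd)^{1/2}}{\cS(u\ep_i\pd)},\qquad
V_i=\exp(D_iv/\ep_i),\qquad I_i=\oint V_i .$$
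The {\em quantum lattice ILW hierarchy} consists of the local operators that commute with $I_1$.
The following fact is known (cf. \cite{FJM,KN1}).

\begin{lemma}
The operators $I_1,\dots,I_4$ commute.
\end{lemma}

\begin{proof}
With $y=y_1-y_2$, the product $V_1(y_1)V_2(y_2)$ is its normally ordered form times
$$\exp\sum_{m\ge1}\frac{[m\ep_3][m\ep_4]}{m}e^{-my}
=\frac{\cosh y-\cosh(u(\ep_3-\ep_4)/2)}{\cosh y-\cosh(u(\ep_1+\ep_2)/2)}.$$
After expansion in $u$, the residue at $y=0$ is the sum of the residues at $y=\pm u(\ep_1+\ep_2)/2$.
The displayed function has opposite residues at these two points.
Since $[\ep_i\pd]D_i/\ep_i$ is independent of $i$,
$$:V_1(y_2+\tfrac{u\ep_1}2)V_2(y_2-\tfrac{u\ep_2}2):\;=\;:V_1(y_2-\tfrac{u\ep_1}2)V_2(y_2+\tfrac{u\ep_2}2):.$$
So $V_{1(0)}V_2$ is a multiple of the difference of two translates of one density, hence a derivative.
The other pairs are the same by symmetry.
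\end{proof}

\subsection{Comparison with the double ramification hierarchy}

\begin{proposition}\label{prop:Miura}
There are a Hodge class $c$ with $s_k\in R[[\hbar]]$,
and densities $b_N\in R[\alpha',\alpha'',\dots]$ of weight at most $N+1$ without constant or linear terms,
such that $\cU=\exp(-\hbar\,b_{1(0)})\exp(-\hbar^2b_{2(0)})\cdots$ has the following properties.
\begin{enumerate}
\item[(i)] $\cU\bar Q_c(1/\ep_i)=\zeta_iI_i$, where $\zeta_i=\lvac\bar Q_c(1/\ep_i)\vac$.
\item[(ii)] If $f$ has exponent $w$, then $\bar f$ commutes with $I_1$
if and only if it is a scalar multiple of $\cU\bar Q_c(w)$.
\item[(iii)] The $s_k$ and $\zeta_1$ are symmetric in $\ep_2,\ep_3,\ep_4$.
At $\ep_2=-\ep_1$ one has $c=1$, $\cU=1$ and $\zeta_1=1/\cS(u\ep_3)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Define $A_i$ and $B$ by
$$I_i=1+\frac{\hbar}{\ep_i}\alpha_0+\frac{\hbar^2}{2\ep_i^2}\oint\alpha^2+\frac{\hbar^3}{\ep_i^3}A_i,
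\qquad B=\frac{A_1-A_2}{\hbar}.$$
The coefficient of $\hbar^j$ in $A_i$ has weight at most $j+3$,
and for $j=0$ it is $E_3$ plus a central element.
The constant term $B_0$ of $B$ commutes with $E_3$.
By Lemma \ref{lm:Rigid}(i) it is $(\ep_1^{-1}-\ep_2^{-1})E_4$ plus a combination of $E_0,\dots,E_3$.
Moreover
\begin{equation}\label{eqn:String}
\pd_\alpha A_1=\frac\hbar{\ep_1}A_1+\frac12\oint\alpha^2 .
\end{equation}
All of this is preserved by automorphisms $\exp(\hbar^Nb_{N(0)})$ of the stated kind.

For a given $c$ let $\cC$ be the $\hbar$-adically closed span of the $h_r$.
It is commutative and stable under $\pd_\alpha$, and the leading coefficients of its elements lie in $\cE$.
By Lemma \ref{lm:Rigid}(i), applied order by order, we have:
\begin{itemize}
\item[$(*)$] If $A'\in\cC$ and $A'\equiv A_1$ modulo $\hbar$,
then anything commuting with $A'$ modulo $\hbar^N$ lies in $\cC$ modulo $\hbar^N$.
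\end{itemize}

Start with $c=1$ and $N=1$. Suppose that, after the conjugations made so far,
$$A_1=A'+\hbar^Nf+O(\hbar^{N+1}),\qquad A'=\sum_r t_rh_r,\qquad t_r\in\hbar^{\max(0,r-3)}R[\hbar].$$
Then $f$ has weight at most $N+3$.
By $(*)$ we have $B=B'+\hbar^Ng+O(\hbar^{N+1})$ with $B'\in\cC$.
So $[A_1,B]=0$ gives $[B_0,f]=[E_3,g]$, and (\ref{eqn:String}) gives $\pd_\alpha f\in\cE$.
Thus Lemma \ref{lm:Rigid}(ii), whose hypotheses are linear over $\bQ$, applies to $f$.
Take $b_N=b$, choosing $b$ linearly in $\bar b$.
Applying $\exp(\hbar^Nb_{N(0)})$ removes the term $[E_3,\bar b]$.
By (\ref{eqn:Linear}), adding a rational multiple of $c_j\hbar^{N+1-2j}$ to $s_j$ absorbs the term with $c_j$.
Here $N+1-2j\ge0$ by the weight bound.
The rest of $f$ lies in $\cE$ and is absorbed in the $t_r$.
In the limit $\cU^{-1}A_1\in\cC$.

Suppose $f$ has exponent $w$ and $\bar f$ commutes with $I_1$.
By $(*)$ we can write $\cU^{-1}\bar f=\sum t'_rh_r$.
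The equation $\pd_\alpha\bar f=\hbar w\bar f$ forces $t'_{r+1}=\hbar wt'_r$.
This proves (ii), the converse being clear.
Taking $f=V_i$ and comparing vacuum expectation values, which $\cU$ preserves, gives (i).

The $b_N$ and $s_k$ were obtained from $A_1$ alone, by operations defined over $\bQ$.
Their coefficients therefore lie in the $\bQ$-algebra generated by those of $A_1$,
which are symmetric in $\ep_2,\ep_3,\ep_4$.
At $\ep_2=-\ep_1$ we have $I_1=\cS(t)\sum t^rE_r$ with $t=\hbar/\ep_1=\pm u\ep_3$.
By induction every $f$ then specializes into $\cE$, and no correction is made. This proves (iii).
\end{proof}

A monomial of $b_N$ with $n$ factors has $2\le n\le(N+1)/2$.
Written in terms of $v$, it enters $\hbar^Nb_N$ with the factor $\hbar^{N-n}$,
and $N-n\ge\max(1,(N-1)/2)$.
So $\cU$ acts on densities of exponent $w$.
We have $\cU v=v+\pd f$, where $f=O(\hbar^2)$ has exponent $0$.
Define the Hamiltonian densities by $H(w)=\cU Q_c(w)-w\,\pd(e^{wv}f)$. Then
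\begin{equation}\label{eqn:H}
H(w)=e^{wv}(1+\hbar^2w^2P),\qquad P\in R[w][v',v'',\dots][[\hbar]].
\end{equation}
By (ii), commutation with $I_1$ determines $\bar H(w)$ up to a scalar.
Remark \ref{rm:Norm} fixes this scalar by an explicit condition.

\section{One-Partition Hodge Integrals and the ILW Hierarchy}
\label{sec:One}

\subsection{One-partition Hodge integrals}

Let $a=a_+$ be a new variable, and put $a_-=\ep_4-a_+$ and $\eta=\hbar^2a_+a_-/\ep_4$.
For a Hodge class $c$ put $\tilde c=c\,\Lambda(-\ep_4)\Lambda(a_+)\Lambda(a_-)$ and
$$W_c(w_1,\dots,w_l)=\sum_{g\ge0}\eta^{g+l-1}\int_{\Mbar_{g,l}}\tilde c\,\prod_{i=1}^l\frac{w_i^2}{1-w_i\psi_i}.$$
The unstable terms are $1$ for $l=1$ and $\eta w_1^2w_2^2/(w_1+w_2)$ for $l=2$.
The disconnected function $W_c^\bullet$ is the sum, over the set partitions of the variables,
of the products of $W_c$ over the blocks.
For $c_0=\prod_{i=1}^4\Lambda(\ep_i)$ we drop the subscript. Thus
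$$W(w_1,\dots,w_l)=\eta^{l-1}\sum_{g\ge0}u^{2g}\int_{\Mbar_{g,l}}
\Lambda_g^\vee(a_+)\Lambda_g^\vee(a_-)\prod_{j=1}^3\Lambda_g^\vee(\ep_j)\prod_{i=1}^l\frac{w_i^2}{1-w_i\psi_i}$$
generates the Calabi--Yau quintuple Hodge integrals.
Let $z_\mu=|\Aut\mu|\prod\mu_i$ and $B_\pm(n)=\binom{n\ep_4/a_\pm}{n}$, and write $B(n)=B_+(n)$.
The one-partition series is
$$G^\bullet(p)=\exp\sum_{\mu\ne\emptyset}\frac{p_\mu}{z_\mu}\prod_i\frac{a\,B(\mu_i)}{\hbar\mu_i}
\cdot W\Big(\frac{\mu_1}a,\dots,\frac{\mu_{l(\mu)}}a\Big).$$
On the operator side, put
$$x(y)=\ep_4D_4^{-1}\log(1+Y)=\sum_{m\ge1}x_mY^m,\qquad
\Gamma_\pm=\exp\sum_{m\ge1}\frac{x_m}{\hbar m}\alpha_{\pm m}.$$
This agrees with (\ref{eqn:Gamma}), and
$\Gamma_+v\Gamma_+^{-1}=v+x(y)$, $\Gamma_-^{-1}v\Gamma_-=v+x(-y)$.
For $n\geq1$ put
$$J_n^\pm=\frac{a_\pm}{\hbar n}H(n/a_\pm)^{\pm a_\pm}=\alpha_{\mp n}+O(\hbar).$$
By (\ref{eqn:Twist}) the $J_n^+$ commute with one another, and so do the $J_n^-$.

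\subsection{Reformulation in terms of relative invariants}

Call a covector {\em regular} if it has the form
$$\lvac\,\delta(\alpha_1,\alpha_2,\dots)\exp\sum_{m\ge1}\frac{\xi_m}{\hbar m}\alpha_m,
\qquad \xi_m\in\bK[a],\quad\delta\in\bK[a][[\hbar,\alpha_1,\alpha_2,\dots]],$$
with $\delta=1$ when all $\alpha_m=0$.
The essential condition is that there is no pole at $a=0$.

\begin{proposition}\label{prop:Cap}
For every Hodge class $c$ with $s_k\in\bK[[\hbar]]$ there are a regular covector $\langle C|$
and an energy preserving operator $T=1+O(\hbar)$ fixing $\vac$ such that
\begin{gather}
Q_c(n/a)^a=\frac{\hbar n}{a}\,T^{-1}\alpha_{-n}T\qquad(n\ne0),\label{eqn:Dress}\\
\langle C|\prod_iQ_c(w_i)^a\vac=\prod_iB(n_i)\cdot W_c^\bullet(w_1,\dots,w_l)\qquad(w_i=n_i/a,\ n_i\ge1).
\label{eqn:Cap}
\end{gather}
\end{proposition}

\begin{proof}
We may treat the $s_k$ as indeterminates.
As in \cite{LLZ1} we use maps to $\bP^1$ relative to $\infty$, with the relative points labelled.
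Let a torus act with tangent weights $a,-a$ at $0,\infty$,
and with weights $a_-,\ep_4$ on the fibres of $\cO(-1)$ at these points. Put
\begin{gather*}
C_{g,\mu}=\int_{[\Mbar_{g,0}(\bP^1,\mu)]^{\rm vir}}e(R^1\pi_*f^*\cO(-1))\,c\,\Lambda(-\ep_4),\\
\langle C|=\lvac\exp\sum_{g,\ \mu\ne\emptyset}\hbar^{2g-2+l(\mu)}\ep_4^{1-g}
\frac{C_{g,\mu}}{|\Aut\mu|}\prod_i\alpha_{\mu_i}.
\end{gather*}
The moduli spaces are proper, so $C_{g,\mu}$ is polynomial in $a$ and $\langle C|$ is regular.

Apply relative virtual localization \cite{GV}.
An edge of degree $n=wa$ contributes
$$\frac{w^n}{n\cdot n!}\prod_{j=1}^{n-1}\Big(\ep_4-\frac jw\Big)=\frac{B(n)}{n\ep_4}.$$
A vertex over $0$ of genus $g$ and valence $l$ contributes
$(a_+a_-)^{g+l-1}\int\tilde c\prod w_i/(1-w_i\psi_i)$.
On the rubber over $\infty$, the Euler class gives $\ep_4$ for each edge
and $\ep_4^{g-1}\Lambda(\ep_4)$ for each connected component of genus $g$.
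These powers of $\ep_4$ and the prefactor together leave $\ep_4^{1-g}$ at each vertex of genus $g$ over $0$.
Therefore $\langle C|=\langle W|T$, where
$$\langle W|\prod_i\hbar w_i\alpha_{-n_i}\vac=\prod_iB(n_i)\cdot W_c^\bullet(w_1,\dots,w_l),
\qquad T=1+\sum_{j\ge0}(-a)^{-j-1}T_j .$$
Here $T_j$ is the operator of disconnected rubber integrals of $c\,\psi^j$,
with the factor $\hbar^{2g-2+n}$ for a component with $n$ relative points.
The class $\psi$ is the target cotangent class at the end attached to $\bP^1$.

We use the usual rubber calculus \cite[\S1.5]{MP}.
Only domains with one nontrivial component contribute to $T_0$, so $\hbar\pd_\hbar T_0=M$.
By the dilaton equation, $\hbar\pd_\hbar$ amounts to adding a marked point with its cotangent class.
One factor $\psi$ then equals the divisor where the rubber breaks
with the marked point in the part away from $\bP^1$.
Hence $\hbar\pd_\hbar T_j=T_{j-1}M$, that is, $\hbar\pd_\hbar T=-TM/a$.
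So the right side of (\ref{eqn:Dress}) solves
$$(\hbar\pd_\hbar-1)Z=[M,Z]/a,\qquad Z=\hbar n\alpha_{-n}/a+O(\hbar^2).$$
The left side solves the same problem, by (\ref{eqn:Rec}) and Lemma \ref{lm:NoV1}.
The solution is unique because $M=O(\hbar)$.
This proves (\ref{eqn:Dress}), and (\ref{eqn:Cap}) follows.
\end{proof}

Consider the term of order $\hbar^{2k}$ and linear in $s_k$ in
$\hbar\langle C|\alpha_{-1}\vac=\ep_4W_c(1/a)\lvac\alpha_1T\alpha_{-1}\vac$.
Its residue at $a=0$ vanishes, which gives the known equality
\begin{equation}\label{eqn:kappa2}
\int_{\Mbar_{k,1}}\frac{\ch_{2k-1}\,\Lambda(1)}{1-\psi_1}=\kappa_k\neq0 .
\end{equation}

\subsection{A vanishing residue}

From now on $c$ is the class of Proposition \ref{prop:Miura}.
Near $Y=-1$ use the coordinate $t=y-\pi\sqrt{-1}$.
The function $x$ is singular at $t=0$, but $V_4[x]=1-e^t$ is not.

\begin{lemma}\label{lm:Null}
For every integer $j\ge1$ and every power series $\varphi(t)=\sum\varphi_it^i/i!$,
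$$\Res_{t=0}H(j/\ep_4)[x+\varphi]=0 .$$
\end{lemma}

\begin{proof}
Call this residue $\Phi[\varphi]$.
It lies in $e^{j\varphi_0/\ep_4}\bK[\varphi_1,\varphi_2,\dots][[\hbar]]$.
The Wick product of $V_4$ and $H(j/\ep_4)$, evaluated on $x+\varphi$, is
$$(1-e^{t_1})V_4[\varphi](t_1)\cdot H(j/\ep_4)[x+\varphi+\omega_{t_1}](t_2),
\qquad\omega_{t_1}(t)=\frac{\hbar^2}{\ep_4}(D_4\Pi)(t-t_1).$$
Each coefficient in $\hbar$ has poles only along $t_2=0$ and $t_1=t_2$.
The residue along $t_1=t_2$ is the derivative of a Laurent series in $t_2$,
because $I_4$ commutes with $\bar H(j/\ep_4)$.
Deforming the $t_1$-contour, we get
$$\Res_{t_1=0}\,(1-e^{t_1})V_4[\varphi](t_1)\,\Phi[\varphi+\omega_{t_1}]=0 .$$
Suppose $\Phi\neq0$, with leading term $\hbar^N\Phi_N$.
Put $z(t)=(1-e^t)e^{\varphi(t)/\ep_4}$.
The term without $\omega_{t_1}$ is regular at $t_1=0$.
So the coefficient of $\hbar^{N+2}$ says that $\Phi_N$ is killed by
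$$\nabla=\sum_{i\ge0}z^{(i+1)}(0)\frac{\pd}{\pd\varphi_i}.$$
We have $\nabla\varphi=z'$, so $\nabla z=zz'/\ep_4$.
Let $t=\sum_{m\ge1}\tau_mz^m$ be the inverse series.
Then
$$\bK[e^{\pm\varphi_0/\ep_4},\varphi_1,\varphi_2,\dots]=\bK[\tau_1^{\pm1},\tau_2,\tau_3,\dots],
\qquad\nabla=-\ep_4^{-1}\pd/\pd\tau_1 .$$
Hence $\Phi_N\in\bK[\tau_2,\tau_3,\dots]$.
But $\tau_m$ has degree $-m$ in $e^{\varphi_0/\ep_4}$, while $\Phi_N$ has degree $j>0$.
This is a contradiction.
\end{proof}

\subsection{Identification of the covector}

Write $H_n=H(n/a)^a$, $w=n/a$ and $\beta=w\ep_4$.
By (\ref{eqn:Twist}) we have $H_n=UQ_c(w)^aU^{-1}$,
where $U$ is the product of the operators $\exp(-\hbar^Nb_N^a)$, rescaled so as to fix $\vac$.
Each $\hbar^Nb_N^a$ is the zero mode of an element of $\hbar R[a,\hbar][v',v'',\dots]$.
Moving it past the exponential in a regular covector only adds $\sum\xi_mY^m$ to $v$.
So $\langle C'|=\langle C|U^{-1}$ is regular,
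and (\ref{eqn:Cap}) holds with $\langle C'|$ and $H$ in place of $\langle C|$ and $Q_c$.
By (\ref{eqn:Dress}), for $m,n\geq1$,
\begin{equation}\label{eqn:Heis}
H_{-m}\vac=0,\qquad[H_{-m},H_n]=-\delta_{m,n}\hbar^2m^3/a^2 .
\end{equation}
We now continue matrix elements in $n$, an idea used for linear Hodge integrals in \cite{OP}.

\begin{lemma}\label{lm:Rational}
Let $\langle Z|$ be $\langle C'|$ or $\lvac\Gamma_+$, and let $|\chi\rangle\in F^{(0)}$. Then
$\langle Z|H_n|\chi\rangle=B(n)\rho(n)$ for $n\ge1$, where $\rho\in\bK(a,n)((\hbar))$ has these properties:
\begin{enumerate}
\item[(i)] $\rho(n)=\langle Z|\chi\rangle+O(n^2)$ at $n=0$;
\item[(ii)] the only poles of $\rho$ are simple poles at negative integers $n=-m$, with residues
$-m(a_-/\ep_4)B(m)\langle Z|H_{-m}|\chi\rangle$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $\langle C'|$ it suffices to take $|\chi\rangle=\prod_{i\ge2}H_{n_i}\vac$, since these vectors span.
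Then $\rho=\prod_{i\ge2}B(n_i)\cdot W_c^\bullet(w,w_2,\dots)$, and (i) is clear.
The only poles come from the unstable terms $\eta w^2w_i^2/(w+w_i)$.
Such a term has residue $\eta m^4/a^3$ at $n=-m=-n_i$.
By (\ref{eqn:Heis}) this is (ii).

For $\lvac\Gamma_+$, put $\varphi=-ay+\hbar\sum_{m>0}\alpha_mY^{-m}$.
The matrix element is the constant term of
$$\lvac H(w)[x+\varphi]\,\Gamma_+|\chi\rangle=Y^{-n}(1+Y)^\beta\,r(w,Y).$$
Each coefficient of $r$ in $\hbar$ is a finite combination of $1$, $Y^{-p}$ and $(1+Y)^{-p}$, $p\ge1$,
with coefficients polynomial in $w$.
We obtain $\rho$ from $r$ by the substitutions
\begin{equation}\label{eqn:Subst}
Y^{-p}\mapsto\prod_{i=1}^p\frac{\beta-n-i+1}{n+i},\qquad
(1+Y)^{-p}\mapsto\prod_{i=0}^{p-1}\frac{\beta-n-i}{\beta-i}.
\end{equation}

At $n=0$ these expressions are regular, with values $0$ and $a_-/\ep_4$.
By (\ref{eqn:H}), $r=\langle Z|\chi\rangle+wr_1+O(w^2)$,
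where $r_1$ is a combination of the $Y^{-p}$ and of $x-\ep_4\log(1+Y)$.
The latter vanishes at $Y=0$ and $Y=\infty$.
So it is a combination of the $(1+Y)^{-p}$ whose coefficients sum to zero. This proves (i).

At $n=-m$ the first expression in (\ref{eqn:Subst}) has residue
$-m(a_-/\ep_4)B(m)\binom{\beta}{p-m}$, and $\binom\beta{p-m}=\oint Y^{m-p}(1+Y)^\beta$.
The other terms of $r$ contribute neither to this residue nor to $\langle Z|H_{-m}|\chi\rangle$.
This gives the residues in (ii).

It remains to exclude poles at $\beta=j\ge1$.
For $p>j$ the second expression has a simple pole there, whose residue in $\beta$ is
$$\frac1{j!}\prod_{i=0}^j(i-n)\cdot(-1)^{p-1-j}\binom{-n-1}{p-1-j}.$$
Up to a factor independent of $p$, this is $\Res_{Y=-1}Y^{-n-1}(1+Y)^{j-p}dY$.
The total residue therefore vanishes by Lemma \ref{lm:Null}.
\end{proof}

\begin{proposition}\label{prop:State}
We have $\langle C'|=\lvac\Gamma_+$. Hence, for $w_i=n_i/a$ and $n_i\ge1$,
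\begin{equation}\label{eqn:OneC}
\lvac\Gamma_+\prod_iH(w_i)^a\vac=\prod_iB(n_i)\cdot W_c^\bullet(w_1,\dots,w_l).
\end{equation}
\end{proposition}

\begin{proof}
Let $\xi=\sum\xi_mY^m$ be the series attached to the regular covector $\langle C'|$.
Setting $\hbar=0$ in $\langle C'|H_n\vac$ gives $\oint Y^{-n}e^{w\xi}=B(n)$ for all $n\ge1$.
This determines $\xi$ recursively, so $\xi=\ep_4\log(1+Y)=x+O(\hbar^2)$. Therefore
$$\langle\Delta|=\langle C'|-\lvac\Gamma_+=\lvac\delta\,\Gamma_+,$$
where $\delta\in\bK[a][[\hbar,\alpha_1,\alpha_2,\dots]]$ vanishes when all $\alpha_m=0$.
Suppose $\delta\ne0$.
Let $\hbar^N$ be the lowest power of $\hbar$ in $\delta$.
Let $\delta_0$ be the part of its coefficient with the least number $l\ge1$ of factors $\alpha_m$.

Put $O_n=(H_n-B(n))/\hbar$. By (\ref{eqn:H}),
$$\Gamma_+O_n\Gamma_+^{-1}=L_n+O(\hbar),\qquad L_n=w\sum_{m\le n}\binom{\beta}{n-m}\alpha_{-m}.$$
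So $\langle\Delta|O_{n_1}\cdots O_{n_k}\vac=O(\hbar^{N+1})$ for $k<l$.
Fix $n_2,\dots,n_l\geq1$ and take $|\chi\rangle=O_{n_2}\cdots O_{n_l}\vac$.
The coefficient of $\hbar^N$ in $\langle\Delta|O_n|\chi\rangle/B(n)$ is $wP(n)$, where
\begin{equation}\label{eqn:P}
P(n)=\sum_{m\ge1}d_m\frac{\binom\beta{n-m}}{\binom\beta n}
=\sum_{m\ge1}d_m\,a^m\prod_{i=1}^m\frac{1-(i-1)/n}{\ep_4-a+ia/n}
\end{equation}
and $d_m=\lvac\delta_0\,\alpha_{-m}L_{n_2}\cdots L_{n_l}\vac\in a^{-n_2-\dots-n_l}\bK[a]$.

By linearity, Lemma \ref{lm:Rational} holds for $\langle\Delta|$,
and $wP(n)$ is the coefficient of $\hbar^N$ in $(\rho(n)-\rho(0))/\hbar$.
By (\ref{eqn:Heis}), the vector $\hbar^{-1}H_{-m}|\chi\rangle$ is a $\bK(a)$-multiple of
a product of $l-2$ operators $O_{n_i}$ applied to $\vac$, or zero.
So the residues vanish at order $\hbar^N$.
Hence $P$ is a polynomial in $n$ over $\bK(a)$, and $P(0)=0$ by (i).

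Now expand (\ref{eqn:P}) as a Laurent series in $a$.
Each coefficient receives finitely many terms, so it is a polynomial in $1/n$.
It is also a polynomial in $n$ without constant term, and hence it vanishes.
Thus $P=0$, and $\lvac\delta_0L_{n_1}\cdots L_{n_l}\vac=0$ for all $n_i\ge1$.
The creation parts of the $L_n$ are triangular in the $\alpha_{-m}$, so $\delta_0=0$.
This is a contradiction.
\end{proof}

\subsection{One-partition Hodge integrals and the ILW hierarchy}

Let $\gamma(t)\in\bQ[\ep_1^{\pm1},t][[u^2]]$ be the series determined by
$$\gamma(0)=1,\qquad\gamma(t-\ep_1)=\cS(ut)\,\gamma(t).$$
Evaluating at multiples of $\ep_1$ shows that $\gamma(-\ep_1)=1$ and $\gamma(t)\gamma(-t)=1/\cS(ut)$.
We can now identify the class $c$, which gives the first main result.

\begin{theorem}\label{thm:One}
The quantum lattice ILW hierarchy is conjugate under $\cU$ to the quantum double ramification hierarchy of
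$c=\Lambda(\ep_1)\Lambda(\ep_2)\Lambda(\ep_3)\Lambda(\ep_4)$,
and $\zeta_1=\gamma(\ep_2)\gamma(\ep_3)\gamma(\ep_4)$.
The one-partition Calabi--Yau quintuple Hodge integrals are given by
$$G^\bullet(p)=\lvac\,\Gamma_+\exp\Big(\sum_{n\ge1}\frac{p_n}nJ_n^+\Big)\vac .$$
\end{theorem}

\begin{proof}
By (\ref{eqn:OneC}) it suffices to prove the first sentence.
Take $l=1$ and $a=n\ep_1$ in (\ref{eqn:OneC}).
By Proposition \ref{prop:Miura}(i) and the $q$-binomial theorem,
$$B(n)W_c(1/\ep_1)=\zeta_1\oint Y^{-n}\exp\sum_{m\ge1}\frac{(-1)^{m-1}[m\ep_4]}{m\,[m\ep_1]}Y^m
=\zeta_1\prod_{j=1}^n\frac{[\ep_4-(j-1)\ep_1]}{[j\ep_1]}.$$
This says that $W_c(1/\ep_1)=\zeta_1\gamma(a_+)\gamma(a_-)/\gamma(\ep_4)$ at $a=n\ep_1$.
Both sides have coefficients polynomial in $a$, so the equality holds for all $a$.
Define $d_k\in R[[\hbar]]$ by
$$\zeta_1=(1-d_0)\gamma(\ep_2)\gamma(\ep_3)\gamma(\ep_4),\qquad c=c_0\exp\sum_{k\ge1}d_k\ch_{2k-1}.$$
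By Proposition \ref{prop:Miura}(iii), each $d_k$ is symmetric in $\ep_2,\ep_3,\ep_4$
and vanishes at $\ep_2=-\ep_1$. We have
$$W_c(1/\ep_1)=(1-d_0)\,\Xi,\qquad\Xi=\gamma(\ep_2)\gamma(\ep_3)\gamma(a_+)\gamma(a_-).$$

Suppose some $d_k$ is nonzero.
Let $N$ be the least order in $\hbar$ among the series $\hbar^{2k}d_k$, and write
$\hbar^{2k}d_k=\hbar^Ne_4^{k-\lfloor N/2\rfloor}f_k+O(\hbar^{N+1})$ with $f_k\in R$.
At order $\hbar^N$ the class $\ch_{2k-1}$ enters $W_c-W$ only in genus $k$, and only linearly. Hence
$$\Xi-W(1/\ep_1)=\hbar^Ne_4^{-\lfloor N/2\rfloor}\sum_{k\le N/2}f_k\Theta_k+O(\hbar^{N+1}),$$
where $\Theta_0=1$ and
$$\Theta_k=\ep_1^{-2}\int_{\Mbar_{k,1}}
\frac{\ch_{2k-1}\,\Lambda_k^\vee(a_+)\Lambda_k^\vee(a_-)\prod_{j=1}^3\Lambda_k^\vee(\ep_j)}{1-\psi_1/\ep_1}.$$
The left side is a series in $u^2=\hbar^2/e_4$ whose coefficients are symmetric polynomials in $\ep_3,a_+,a_-$.
So $\sum f_k\Theta_k$ is such a polynomial.

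Work over $\bQ(\ep_1,\ep_2)$, with the variables $t=\ep_3$ and $z=a_+a_-$.
Put $\sigma=-\ep_1-\ep_2$, so that $\ep_4=\sigma-t$.
A symmetric polynomial in $\ep_3,a_+,a_-$ is a polynomial in $z+t(\sigma-t)$ and $tz$.
If its total degree in these two generators is $k$, then its degree in $z$ is $k$,
and its leading coefficient is a polynomial in $t$ of degree at most $k$.

The polynomial $\Theta_k$ has degree at most $k$ in $z$.
Its coefficient $\theta_k(t)$ of $z^k$ is obtained by deleting $\Lambda_k^\vee(a_+)\Lambda_k^\vee(a_-)$.
For $k\ge1$, (\ref{eqn:kappa2}) gives
$$\theta_k(t)=\kappa_k(\ep_2t)^k/\ep_1+O(1)\qquad(\ep_1\to0).$$
So $\theta_k$ has degree exactly $k$ in $t$, and $\theta_k(\sigma)\ne0$.
The same holds for $\theta_0=1$.

Let $k$ be the largest index with $f_k\ne0$.
Then $f_k\theta_k$ is a polynomial in $t$ of degree at most $k$.
So $f_k$ has no pole at $t=\infty$ or at $t=\sigma$.
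It is invariant under $t\mapsto\sigma-t$, so it has no pole at $t=0$.
An element of $R$ has no other poles, so $f_k$ is independent of $t$.
By the symmetry $\ep_2\leftrightarrow\ep_3$ it depends only on $\ep_1$.
It vanishes at $\ep_2=-\ep_1$, so it is zero.
This contradiction shows that all the $d_k$ vanish.
\end{proof}

\begin{remark}
The proof gives $W(1/\ep_1)=\gamma(\ep_2)\gamma(\ep_3)\gamma(a_+)\gamma(a_-)$,
which is the one-point formula conjectured in \cite{GPS}.
\end{remark}

\begin{remark}\label{rm:Norm}
At $a_-=-\ep_3$ two Hodge factors cancel, and the Mari\~no--Vafa formula \cite{LLZ1} gives
$$W(n/a)=\frac{\prod_{j=1}^{n-1}\cS(u\ep_3(j+n\ep_2/a))}{\prod_{j=1}^n\cS(u\ep_3j)}.$$
The density $H(w)$ does not depend on $a$.
So the case $l=1$ of (\ref{eqn:OneC}) at this one value of $a$ fixes the scalar factor in $\bar H(w)$.
Our operators are thus computable from $I_1$ and this product alone.
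\end{remark}

\section{Two-Partition Hodge Integrals and the ILW Hierarchy}
\label{sec:Two}

\subsection{Two-partition Hodge integrals}

Define
$$G^\bullet(p^+,p^-)=\exp\sum_{(\mu^+,\mu^-)\neq(\emptyset,\emptyset)}
\frac{p^+_{\mu^+}p^-_{\mu^-}}{z_{\mu^+}z_{\mu^-}}
\prod_{\pm,\,i}\frac{a_\pm B_\pm(\mu_i^\pm)}{\hbar\mu_i^\pm}\cdot
W\Big(\frac{\mu^+}{a_+},\frac{\mu^-}{a_-}\Big).$$

\begin{theorem}\label{thm:Two}
For $\ep_1+\ep_2+\ep_3+a_++a_-=0$,
$$G^\bullet(p^+,p^-)=\lvac\exp\Big(\sum_{n\ge1}\frac{p^-_n}nJ_n^-\Big)\,\Gamma_-\Gamma_+
\exp\Big(\sum_{n\ge1}\frac{p^+_n}nJ_n^+\Big)\vac .$$
\end{theorem}

\begin{proof}
Since $D_4$ is even, $x(y)-x(-y)=\ep_4y$ as analytic functions at each order in $\hbar$. Put
\begin{equation}\label{eqn:X}
X=x(y)-a_+y=x(-y)+a_-y,\qquad X_0=\ep_4\log(1+Y)-a_+y .
\end{equation}
For $\langle\chi'|$ and $|\chi\rangle$ of finite energy,
$$\langle\chi'|\Gamma_-\,H(w)[v+X]\,\Gamma_+|\chi\rangle=e^{wX_0}r,$$
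where the coefficients of $r$ in $\hbar$ lie in $\bK(a)[w,Y^{\pm1},(1+Y)^{-1}]$.
Integration by parts gives
$$e^{wX_0}r=\rho(w)e^{wX_0}+\pd(e^{wX_0}s).$$
The only denominators introduced are $wa_\pm+j$ and $w\ep_4-j+1$ with $j\ge1$,
and these do not vanish at $w=n/a_+$ or $w=n/a_-$ for $n\ge1$.
Take the constant term at $Y=0$ for $w=n/a_+$, and at $Y=\infty$ for $w=n/a_-$. We get
\begin{align*}
\langle\chi'|\Gamma_-\Gamma_+H(n/a_+)^{a_+}|\chi\rangle&=B_+(n)\rho(n/a_+),\\
\langle\chi'|H(n/a_-)^{-a_-}\Gamma_-\Gamma_+|\chi\rangle&=B_-(n)\rho(n/a_-).
\end{align*}

Now let $\langle\chi'|=\lvac\prod H(\mu_i^-/a_-)^{-a_-}$ and $|\chi\rangle=\prod H(\mu_i^+/a_+)^{a_+}\vac$,
and put $b=\prod B_\pm(\mu_i^\pm)$.
The theorem asserts that
$$\langle\chi'|\Gamma_-\Gamma_+|\chi\rangle=b\,W^\bullet(\mu^+/a_+,\mu^-/a_-).$$
For empty $\mu^-$ this is Theorem \ref{thm:One}.
Suppose it holds for a given $\mu^-$ and all $\mu^+$.
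Then $\rho(w)=b\,W^\bullet(w,\mu^+/a_+,\mu^-/a_-)$ at every $w=n/a_+$.
Both sides have coefficients rational in $w$, so they are equal.
Evaluating at $w=n/a_-$ proves the assertion with the part $n$ added to $\mu^-$.
\end{proof}

\subsection{Triple Hodge integrals}

Put $\ep_2=-\ep_1$, $\hbar=u\ep_1\ep_4$, $q=e^{u\ep_1}$ and $r=a_+/a_-$.
Then $c=1$, $\cU=1$, $M=\hbar K$ and $T=e^{-\hbar K/a}$. By (\ref{eqn:Dress}),
$$J_n^+=q^{(1/r+1)K}\alpha_{-n}q^{-(1/r+1)K},\qquad J_n^-=q^{-(r+1)K}\alpha_nq^{(r+1)K}.$$
The square root in (\ref{eqn:Gamma}) becomes $1/(q^{m/2}-q^{-m/2})$.
So Theorem \ref{thm:Two} specializes to (\ref{eqn:Zhou}),
and we recover the KP and $2$-Toda $\tau$-functions of \cite{Zho}.
A different limit removes the Calabi--Yau condition.

\begin{corollary}\label{cor:Triple}
Let $\ep_1,a_+,a_-$ be independent, and put $\ep_4=a_++a_-$ and $\hbar^2=-\lambda^2\ep_1\ep_4$.
Define $W$ and $G^\bullet$ with $\tilde c=\Lambda(\ep_1)\Lambda(a_+)\Lambda(a_-)$.
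Then the formula of Theorem \ref{thm:Two} holds,
with $I_1$ and $\Gamma_\pm$ defined by $D_1=D_4=\cS(\lambda\pd)$.
\end{corollary}

\begin{proof}
Let $\ep_2\to\infty$ with $\hbar,\ep_1,a_\pm$ fixed.
Then $\Lambda(\ep_2)$ and $\Lambda(\ep_3)$ tend to $1$.
Also $u^2\to0$, while $u^2\ep_2^2$ and $u^2\ep_3^2$ tend to $\lambda^2$.
So $D_1$ and $D_4$ tend to $\cS(\lambda\pd)$ coefficientwise.
The coefficients of $H(w)$ are polynomials in those of $A_1$, by the proof of Proposition \ref{prop:Miura}.
They therefore converge, and we may pass to the limit.
\end{proof}

\section{Arbitrary Descendants and the ILW Hierarchy}
\label{sec:All}

We finally remove the restriction on the $w_i$.
For pure $\psi$ integrals, a formula of a similar shape was derived from double ramification cycles
by Buryak \cite{Bur}.

\subsection{Reduction to beta integrals}

Let $w_1,\dots,w_l$ be indeterminates.
Put $y_0=\pi\sqrt{-1}$ and $C_{ij}=\coth((y_i-y_j)/2)$ for $0\le i\ne j\le l$.
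Let $\cR_l$ be the algebra generated by the $C_{ij}$. We have
\begin{gather*}
C_{ij}C_{ik}=1+C_{jk}(C_{ij}-C_{ik}),\qquad\pd_iC_{ij}=\tfrac12(1-C_{ij}^2),\\
X_0'(y_i)=\tfrac12(a_--a_++\ep_4C_{i0}).
\end{gather*}
Put $\Omega=\exp\sum w_iX_0(y_i)$ and $\nabla_i=\Omega^{-1}\circ\pd_i\circ\Omega$.
Call the elements of $\sum_i\nabla_i\cR_l$ {\em exact}.
For $i,j\geq1$, the residue of $\Omega r$ along $y_i=y_j$ defines an element of $\cR_{l-1}$,
for which the merged variable carries $w_i+w_j$.
We call it a {\em residue} of $r$. Residues of exact elements are exact.

Choose distinct $\vartheta_i\in(-\pi,\pi)$, and let $\Sigma=\prod_i(\bR+\sqrt{-1}\vartheta_i)$.
Elements of $\cR_l$ are bounded on $\Sigma$.
For numerical parameters with $\mathrm{Re}(w_ia_\pm)<0$,
exact elements therefore have zero integral against $\Omega$, while
\begin{equation}\label{eqn:Beta}
\int_\Sigma\Omega\,dy=\prod_i\frac{\Gamma(-w_ia_+)\Gamma(-w_ia_-)}{\Gamma(-w_i\ep_4)}\ne0 .
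\end{equation}

\begin{lemma}\label{lm:Beta}
If all residues of $r\in\cR_l$ are exact, then $r$ is a constant plus an exact element.
The reduction introduces only the denominators $\ep_4\sum_{i\in I}w_i-p$,
with $I\neq\emptyset$ and $p\in\bZ_{\ge0}$.
\end{lemma}

\begin{proof}
Let $\cF_l$ be the span of the products of the $C_{ij}$ over the edges of a forest on $\{1,\dots,l\}$.
We first show by induction on $l$ that every $r$ lies in $\cF_l$ modulo exact elements.
Expand $r$ in partial fractions in $y_1$.
Using $\nabla_1$, lower the powers of each $C_{1j}$ with $j\ge2$ to at most one, and then remove $C_{10}$.
The last step divides by the numbers $w_1\ep_4-p$.
We are left with $r_0+\sum_{j\ge2}C_{1j}r_j$, where $r_0$ and the $r_j$ do not involve $y_1$.

Reduce $r_j$ by induction, using the operators $\nabla'_k$ in which $w_j$ is replaced by $w_1+w_j$.
We have $C_{1j}\nabla_k's=\nabla_k(C_{1j}s)$ for $k\ne j$, and
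$$C_{1j}\nabla_j's=(\nabla_1+\nabla_j)(C_{1j}s)-\tfrac12w_1\ep_4(1-C_{10}C_{j0})s .$$
After removing $C_{10}$, the last term only changes $r_0$.
Finally reduce $r_0$ by induction.

It remains to show that an element of $\cF_l$ with exact residues is constant.
By (\ref{eqn:Beta}), this implies that an exact element of $\cF_l$ is zero.
We use induction again.
The residues lie in $\cF_{l-1}$ and are exact, so they vanish.
The element is then a rational function of the $e^{y_i}$ without poles on $(\bP^1)^l$, hence a constant.
\end{proof}

\subsection{The $l$-point functions}

\begin{theorem}\label{thm:All}
Let $\ep_1+\ep_2+\ep_3+a_++a_-=0$, $e_4\ne0$ and $\mathrm{Re}(w_ia_\pm)<0$.
With $X$ as in (\ref{eqn:X}), the following holds coefficientwise in $\hbar$:
$$W^\bullet(w_1,\dots,w_l)=\prod_{i=1}^l\frac{\Gamma(-w_i\ep_4)}{\Gamma(-w_ia_+)\Gamma(-w_ia_-)}
\int_\Sigma\lvac\prod_{i=1}^lH(w_i)[v+X](y_i)\vac\,dy .$$
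\end{theorem}

\begin{proof}
By Wick's theorem the integrand is $\Omega r$ with $r\in\cR_l[[\hbar]]$.
Its residue along $y_i=y_j$ is the correlator in which the two fields are replaced by $H(w_i)_{(0)}H(w_j)$.
This density is a derivative, because the Hamiltonians commute.
By Lemma \ref{lm:Beta}, $r=\rho(w_1,\dots,w_l)$ modulo exact elements,
where the coefficients of $\rho$ are rational functions.
By (\ref{eqn:Beta}) the right side of the theorem equals $\rho$.

The denominators in Lemma \ref{lm:Beta} do not vanish at $w_i=n_i/a_+$, $n_i\geq1$,
when $a_+$ is an indeterminate.
At such a point take the constant term of $\Omega r$ in the region $1>|Y_1|>\dots>|Y_l|$. This gives
$$\lvac\Gamma_+\prod_iH(w_i)^{a_+}\vac=\rho\prod_iB(n_i).$$
By Theorem \ref{thm:One}, $\rho=W^\bullet$ at these points.
They are Zariski dense, so $\rho=W^\bullet$.
\end{proof}

In each genus the stable part of $W$ is a polynomial in the $w_i$.
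So Theorem \ref{thm:All} expresses every Calabi--Yau quintuple Hodge integral on $\Mbar_{g,l}$, $l\ge1$,
with arbitrary powers of the $\psi$ classes, through the quantum lattice ILW hierarchy.
The limit in Corollary \ref{cor:Triple} does the same for triple Hodge integrals with arbitrary weights.

\end{document}
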